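\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\tree}{\mathcal{T}}
\newcommand{\hg}{\mathfrak{h}}
\newcommand{\fg}{\mathfrak{f}}
\newcommand{\vp}{\varphi}
\newcommand{\id}{\mathrm{id}}
\newcommand{\no}{\medskip\noindent}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Anosov diffeomorphisms of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the theorem of Franks and Newhouse, an Anosov diffeomorphism with
one-dimensional unstable leaves is topologically conjugate to a toral
automorphism. In this paper we treat two-dimensional unstable leaves, the
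first case in which nonabelian nilmanifolds occur. We prove that such a
diffeomorphism is conjugate to an affine automorphism of an
infranilmanifold if and only if it is transitive and has no asymptotic
stable leaves, and also if and only if it has global product structure
and acts with exponential growth on the fundamental group. Neither
criterion involves pinching, conformality or regularity of the foliations.

As a corollary, global product structure alone suffices in codimension
two when the fundamental group has polynomial Dehn function. In dimension
five, either criterion forces the manifold to be homeomorphic to a flat
one.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A $C^1$ diffeomorphism $f$ of a closed connected manifold $M$ is
\emph{Anosov} if its derivative preserves a splitting $TM=E^s\oplus E^u$,
contracting $E^s$ and expanding $E^u$ uniformly. We call $f$
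\emph{algebraic} if it is topologically conjugate to a hyperbolic affine
automorphism of an infranilmanifold. All known examples are algebraic, and
the classification problem raised by Smale \cite{Sm} has two parts:
\begin{itemize}
\item[(i)] to find the infranilmanifolds which carry a hyperbolic
automorphism;
\item[(ii)] to decide whether every Anosov diffeomorphism is algebraic.
\end{itemize}
Part (i) leads to the real and rational Anosov Lie algebras, which
J. Lauret and C. Will \cite{LW} classified up to dimension $8$ (see
\cite{De} for a correction to their list of signatures). Such lists
describe all Anosov diffeomorphisms only to the extent that (ii) is known.

The answer to (ii) is affirmative when $M$ is an infranilmanifold
\cite{Fr,Ma} and when one of the two bundles has dimension one
\cite{Fr,Ne}. In higher codimension it has been obtained under additional
geometric or quantitative assumptions. M. Brin and A. Manning \cite{BrM}
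require the rates of contraction and expansion to be pinched (see also
\cite{Nk}). For bundles of real dimension two there are results under
conformality assumptions \cite{KS}, and for holomorphic $f$ by
\'E. Ghys \cite{Gh} and J. Zhang \cite{Zh}. One says that $f$ has
\emph{global product structure} if, on the universal cover $\Mt$, each
stable leaf meets each unstable leaf in exactly one point. A. Hammerlindl
\cite{Ha} proved that $f$ is algebraic if it has this property with
polynomial bounds on the position of the intersection point, and noted
that it is unclear whether the bounds are needed.

The aim of this paper is to give criteria in codimension two which impose
no bounds of this kind. Let $F$ be a lift of $f$ to $\Mt$, let $W^s(x)$
and $W^u(x)$ be the leaves through $x\in\Mt$, and let $d$, $d^s$, $d^u$
be the distances in $\Mt$ and along the leaves. We say that $f$ has
\emph{asymptotic stable leaves} if there is a continuous map $h$ from a
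stable leaf to a stable leaf such that $h(y)\in W^u(y)\setminus\{y\}$ for
all $y$ and
$$
\sup_y d^u(y,h(y))<\infty,\qquad \inf_y d^u(y,h(y))=0.
$$
We also put
\begin{equation}\label{defL}
L_n=\max\{d(F^nx,F^ny):d(x,y)\le 1\},\qquad L=\lim_{n\to\infty}L_n^{1/n}.
\end{equation}
The number $\log L$ is the \emph{fundamental group entropy} of $f$ (see
\cite{Bo}). It is positive as soon as a single homotopy class of loops is
stretched exponentially, for instance if $f$ has an eigenvalue of modulus
greater than $1$ on $H_1(M;\RR)$.

Our main result, Theorem \ref{main}, is that \emph{if $\dim E^u=2$, in
any dimension of $M$, the following conditions are equivalent:}
\begin{itemize}
\item[(a)] \emph{$f$ is algebraic;}
\item[(b)] \emph{$f$ is transitive and has no asymptotic stable leaves;}
\item[(c)] \emph{$f$ has global product structure and $L>1$.}
\end{itemize}
Condition (b) assumes nothing about the topology of $M$. Thus a transitive
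counterexample in codimension two, on a simply connected $5$-manifold
say, must have two stable leaves which stay at bounded distance and come
arbitrarily close. Condition (c) replaces Hammerlindl's polynomial bounds
by a condition on the homotopy class of $f$, which is automatic when
$\pi_1(M)$ has polynomial Dehn function (Corollary \ref{dehn}). Combined
with \cite{LW}, the theorem identifies $M$ in low dimensions (Corollary
\ref{low}). We do not settle (ii) in codimension two: we do not know
whether asymptotic leaves can exist, nor whether global product structure
implies $L>1$.

The proofs use the two extreme rates of growth in an unstable leaf. Under
(c), the fastest rate gives a pseudometric on the plane of stable leaves
which is invariant under $\pi_1(M)$ (Section \ref{gps}); the construction
imitates Patterson's \cite{Pt}. Either its fibres are small and the
holonomy is bounded, or they are all unbounded and the plane looks like a
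tree on a large scale. In the second case a planar version of the counting
argument of Burton and Keane \cite{BK} shows that the tree is a line, and
a flux homomorphism shows that $\pi_1(M)$ is virtually metabelian (Section
\ref{clagps}). Under (b) we use the curves of slowest growth, an idea
familiar from the work of Pansu \cite{Pa} on boundaries of negatively
curved spaces. Their stable holonomies are globally defined and
equicontinuous (Section \ref{tame}, valid in all dimensions). Either they
enclose a disc, or they are the orbits of a flow commuting with the
holonomy, and then (c) follows (Section \ref{claas}). The published
results on which we rely are stated in the Appendix.

\section{Tame sets in unstable leaves}\label{tame}

Let $\Gamma$ be the deck group of $\Mt$ and $\vp(\gamma)=F\gamma F^{-1}$.
We use the lift of an adapted metric, so there are constants
$1<\lambda<\Lambda$ such that $F$ multiplies $d^u$, and $F^{-1}$
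multiplies $d^s$, by a factor between $\lambda$ and $\Lambda$. We write
$B^u(x,r)$ for the closed ball in $W^u(x)$, and diameters of subsets of an
unstable leaf refer to $d^u$. The letters $C$ and $c$ denote positive
constants which may change from line to line. To \emph{pass to a finite
cover} is to replace $\Gamma$ by a characteristic subgroup of finite index.
This affects neither our hypotheses nor the two criteria in (A2) of the
Appendix, through which every conclusion is reached.

Let $K$ be a compact path-connected subset of an unstable leaf and
$\sigma:[0,1]\to W^s(x)$ a path starting at $x\in K$. The \emph{holonomy
along $\sigma$ is defined on $K$} if there is a continuous family of
embeddings $h_t:K\to W^u(\sigma(t))$ such that $h_0=\id$,
$h_t(x)=\sigma(t)$, and each $t\mapsto h_t(z)$ is a path in $W^s(z)$. We
then call $h_1$ a \emph{holonomy} of $K$. The leaves are simply connected,
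so if the holonomy is defined along all paths from $x$, it depends only on
the endpoint. The local product structure and the compactness of $M$ give
the following facts.
\begin{itemize}
\item[(H1)] For each $R$, the holonomy along a stable path of small
diameter issuing from $x$ is defined on $B^u(x,R)$ and changes $d^u$ by an
arbitrarily small amount, uniformly in $x$. The same holds with the two
foliations exchanged.
\item[(H2)] If the holonomy along $\sigma$ is defined on $K$, it is
defined for nearby sets and paths, and it varies continuously.
\item[(H3)] The holonomy along $\sigma$ is defined on $K$ provided that
the sets $h_t(K)$ have bounded diameter for as long as they are defined.
\end{itemize}

\begin{proposition}\label{bounded}
Suppose there are $\varepsilon,R>0$ such that, for every $x$, the
holonomies along all stable paths from $x$ are defined on
$B^u(x,\varepsilon)$ and send it to sets of diameter at most $R$. Then $f$
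is algebraic.
\end{proposition}

\begin{proof}
Conjugating by $F^j$, we see that the holonomies are defined on
$B^u(x,\lambda^j\varepsilon)$ for all $j$, hence on whole unstable leaves.
Fix $x$ and let $\Theta(u,s)$ be the image of $u\in W^u(x)$ under the
holonomy from $x$ to $s\in W^s(x)$. The map $\Theta$ is a local
homeomorphism. Unstable paths lift because $\Theta(\cdot,s)$ is a
homeomorphism onto $W^u(s)$. Stable paths lift because $s$ can be carried
along any stable path issuing from $\Theta(u,s)$. So $\Theta$ is a
covering of $\Mt$, hence a homeomorphism, and $f$ has global product
structure. We use $(u,s)$ as coordinates.

Join two points at distance $r$ by a chain $(u_i,s_i)$, $0\le i\le m$,
with $m\le C(r+1)$, in which $(u_i,s_i)$ is within unstable distance
$\varepsilon$ of $(u_{i+1},s_i)$ and within stable distance $\varepsilon$
of $(u_i,s_{i+1})$. By hypothesis,
$$
d^u((u_0,s),(u_i,s))\le mR\qquad\text{for all $s$ and $i$}.
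$$
Choose $j\le C\log(m+1)$ such that $\lambda^{-j}mR$ is small. By (H1),
after applying $F^{-j}$ the map $(u_i,s)\mapsto(u_0,s)$ sends pairs at
stable distance at most $1$ to pairs at stable distance at most $2$. Hence
$d^s((u_0,s_i),(u_0,s_{i+1}))\le 2(\Lambda^j\varepsilon+1)$. Summing over
$i$, both leaf distances from the given points to $(u_0,s_m)$ are bounded
by a polynomial in $r$, and (A2) applies.
\end{proof}

\begin{definition}
A compact path-connected subset $K$ of an unstable leaf is \emph{tame} if
the holonomies along all stable paths issuing from its points are defined
on $K$ and form an equicontinuous family with respect to $d^u$. A
\emph{limit holonomy} of a tame set is a uniform limit of maps
$\gamma_n\circ h_n$, where $\gamma_n\in\Gamma$ and the $h_n$ are
holonomies of $K$.
\end{definition}

It is enough to test the paths issuing from one point of $K$. Indeed, by
(H1) a set of bounded diameter can be moved in small steps along a path
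issuing from any other point, and the first point then traces a stable
path. Hence compact path-connected subsets of tame sets are tame, and so
is the union of two tame sets which meet. Images of tame sets under
$\Gamma$ and $F^{\pm1}$ are also tame.

\begin{lemma}\label{limits}
Let $K$ be tame and let $g$ be a limit holonomy of $K$.
\begin{itemize}
\item[(i)] $g(K)$ is tame, and $k\circ g$ is a limit holonomy of $K$ for
every limit holonomy $k$ of $g(K)$.
\item[(ii)] If $f$ is transitive, any point of $K$ is sent to any given
point of $\Mt$ by some limit holonomy.
\item[(iii)] If $f$ has no asymptotic stable leaves and $z\ne z'$ lie in
$K$, then $d^u(g(z),g(z'))$ has a positive lower bound independent of $g$.
In particular $g$ is injective.
\end{itemize}
\end{lemma}

\begin{proof}
If a holonomy $k$ is defined on $g(K)$, then $k\circ g$ is a limit
holonomy of $K$ by (H2). The limit holonomies of $K$ have a common modulus
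of continuity, so all holonomies are defined on $g(K)$ by (H3). Their
equicontinuity passes from $K$ to its quotient $g(K)$. This gives (i).
Part (ii) follows from the density of the stable leaves in $M$ and the
Arzel\`a--Ascoli theorem. For (iii), let $h(y)$ be the image of $z'$ under
the holonomy from $z$ to $y\in W^s(z)$. Then $h(y)\neq y$ and
$d^u(y,h(y))$ is bounded, so its infimum must be positive.
\end{proof}

\begin{proposition}\label{exist}
Every Anosov diffeomorphism has a tame arc.
\end{proposition}

\begin{proof}
Let $\ell_n=\min\{d^u(F^nx,F^ny):d^u(x,y)\ge1\}$. The minimum is attained
with $d^u(x,y)=1$, and we have $\ell_n\ge\lambda^n$ and
$\ell_n\le\Lambda^j\ell_{n-j}$ for $j\le n$. We claim that, for all
$j\ge0$,
\begin{equation}\label{modulus}
d^u(F^nx,F^ny)<\Lambda^{-j}\ell_n\quad\Longrightarrow\quad
d^u(x,y)<\lambda^{-j}.
\end{equation}
For $j\le n$ the left side gives $d^u(F^nx,F^ny)<\ell_{n-j}$, so
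$d^u(F^jx,F^jy)<1$. For $j>n$ we use $\ell_n\le\Lambda^n$ to get
$d^u(x,y)<\lambda^{-n}\Lambda^{n-j}\le\lambda^{-j}$.

Choose unstable curves $\alpha_n:[0,1]\to\Mt$ with
$d^u(\alpha_n(0),\alpha_n(1))=1$ such that $F^n\circ\alpha_n$ is a
leafwise geodesic of constant speed $\ell_n$. They are equicontinuous by
\eqref{modulus}. After deck transformations, a subsequence converges to an
unstable curve $\alpha$ with distinct endpoints.

Suppose that the holonomy $h$ along some stable path is defined on the
image of $\alpha$. By (H2) there are holonomies $h_n$ along nearby paths
with $h_n\circ\alpha_n\to h\circ\alpha$, and the paths which they make
the points describe have stable diameter at most some constant $A$. For
$F^nh_nF^{-n}$ these diameters are at most $A\lambda^{-n}$. So for large
$n$, by (H1), this map sends the endpoints of each unit subsegment of
$F^n\circ\alpha_n$ to points at distance at most $2$. Therefore
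$$
d^u(F^nh_n\alpha_n(t),F^nh_n\alpha_n(t'))\le 2(\ell_n|t-t'|+1).
$$
By \eqref{modulus}, $|t-t'|<\Lambda^{-j}/2$ implies
$d^u(h\alpha(t),h\alpha(t'))\le\lambda^{-j}$. This modulus does not depend
on the path, so all holonomies are defined by (H3). Thus the image of
$\alpha$ is tame, and it contains an arc.
\end{proof}

\section{Global product structure and an invariant pseudometric}\label{gps}

In this section $f$ has global product structure and $E^u$ has any
dimension. The space $U$ of stable leaves of $\Mt$ is homeomorphic to each
unstable leaf under the natural projection, and every holonomy induces the
identity of $U$. Both $\Gamma$ and $F$ act on $U$.

The diffeomorphism $f$ is transitive. Indeed, an unstable leaf in an
attracting basic set meets a stable leaf in a repelling one, so the two
basic sets coincide and equal $M$. By (A1) and (A3), $\Gamma$ acts on $U$
freely and with dense orbits, and it preserves a Radon measure $\mu$ of
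full support.

\begin{proposition}\label{pseudo}
If $L>1$, there is a nonzero continuous $\Gamma$-invariant pseudometric
$D$ on $U$ such that $D(Fu,Fv)=L\,D(u,v)$.
\end{proposition}

\begin{proof}
The sequence $L_n+1$ is submultiplicative, so $L_n+1\ge L^n$. Hence
$Z(s)=\sum_{n\ge0}s^{-n}L_n$ is finite for $s>L$ and tends to infinity as
$s\downarrow L$. Put
$$
D_s(x,y)=\frac{1}{Z(s)}\sum_{n\ge0}s^{-n}d(F^nx,F^ny),\qquad x,y\in\Mt,
$$
and let $D$ be the limit of $D_s$ along an ultrafilter as $s\downarrow L$.
It is a $\Gamma$-invariant pseudometric, $D(x,y)\le1$ if $d(x,y)\le1$,
and $D(Fx,Fy)=L\,D(x,y)$. So $d(F^jx,F^jy)\le1$ implies
$D(x,y)\le L^{-j}$. It follows that $D$ is continuous and vanishes along
stable leaves, and thus it descends to $U$.

Choose $j$ with $2L^{-j}<1$. There is a finite set $P\subset\Mt$ such
that, up to a deck transformation, each pair with $d(x,y)\le1$ satisfies
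$d(F^jx,F^jp)\le1$ and $d(F^jy,F^jq)\le1$ for some $p,q\in P$. Then
$$
L_n\le\sum_{p,q\in P}d(F^np,F^nq)+2L_{n-j},\qquad n\ge j.
$$
Multiplying by $s^{-n}/Z(s)$, summing and taking the limit, we get
$1\le\sum D(p,q)+2L^{-j}$. Hence $D\ne0$.
\end{proof}

Let $N(u)$ be the connected component of $u$ in $\{v\in U:D(u,v)=0\}$.
These closed sets are permuted by $\Gamma$ and by $F$.

\begin{proposition}\label{compactfibre}
If $L>1$ and some $N(u)$ is compact, then $f$ is algebraic.
\end{proposition}

\begin{proof}
Let $O(v,r)$ be the component of $v$ in the open set $\{D(v,\cdot)<r\}$.
As $N(u)$ is compact, it has a relatively compact neighborhood on whose
boundary $D(u,\cdot)$ is positive. So $O(u,2r)$ is relatively compact for
some $r>0$. If $\gamma v\in O(u,r)$, then
$\gamma O(v,r)\subset O(u,2r)$. The translates of $O(u,r)$ cover $U$, so
the sets $O(v,r)$ stay in a compact set when $v$ does.

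Since $M$ is compact, there are therefore $\varepsilon,R>0$ with the
following property. For each $x\in\Mt$, with image $v\in U$, the copy of
$O(v,r)$ in $W^u(x)$ contains $B^u(x,\varepsilon)$ and has diameter at
most $R$. Holonomies carry these copies to one another, and Proposition
\ref{bounded} applies.
\end{proof}

\section{Classification under global product structure}\label{clagps}

We now assume that $f$ has global product structure, $L>1$ and
$\dim E^u=2$, so that $U$ is a plane. In view of Proposition
\ref{compactfibre}, we also assume that \emph{every $N(u)$ is unbounded},
that is, not compact. Passing to a finite cover, we may suppose that
$\Gamma$ preserves the orientation of $U$.

Fix a relatively compact open disc $V\subset U$ and a point $u_0\in V$.
The translates $\gamma V$ cover $U$. Call two points $u,v$ \emph{adjacent}
if they lie in a common translate of $V$ or if $v\in N(u)$, and let
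$\delta$ be the resulting graph metric on $U$. The following properties
are immediate.
\begin{itemize}
\item[($\delta$1)] $\Gamma$ acts by isometries, every point is within
distance $1$ of $\Gamma u_0$, and $F^{\pm1}$ are Lipschitz.
\item[($\delta$2)] $D\le C\delta$. Hence
$\delta(F^nu,F^nv)\ge cL^nD(u,v)$, and $\delta$ is unbounded.
\item[($\delta$3)] There is $r_0>0$ such that every $B^u(x,r_0)$ projects
into a translate of $V$.
\item[($\delta$4)] Two adjacent points are joined by a path in $U$ which
stays within $\delta$-distance $2$ of both.
\end{itemize}
For ($\delta$4) with $v\in N(u)$, take the path in the union of the
translates of $V$ which meet $N(u)$. By ($\delta$4), every chain of
adjacent points is \emph{shadowed} by a path. We write
$|v|=\delta(u_0,v)$.

\begin{lemma}\label{thin}
If $v$ and $w$ are joined by a path $\beta$ on which $|\cdot|\ge t$, then
$$
\delta(v,w)\le|v|+|w|-2t+26.
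$$
\end{lemma}

\begin{proof}
Let $\beta_v$ and $\beta_w$ shadow geodesic chains from $u_0$ to $v$ and
$w$. With $\beta$ they form a triangle. Let $Q$ be the union of this
triangle and its bounded complementary components. For $z\in Q$ the
connected unbounded set $N(z)$ meets the triangle. The continuum $Q$ does
not separate the plane, so the triangle is contractible in any
neighborhood of $Q$. Hence it bounds a singular disc within
$\delta$-distance $2$ of its sides.

The interiors of the closed $3$-neighborhoods of the three sides, for the
metric $\delta$, cover this disc, and each contains its side. By (A5)
they have a common point $z$. Then $|z|\ge t-3$, and $z$ is within
distance $5$ of a vertex $v'$ of the geodesic chain from $u_0$ to $v$.
Thus $\delta(v,v')=|v|-|v'|\le|v|-t+8$, and $\delta(v,z)\le|v|-t+13$. The
same holds for $w$.
\end{proof}

We now use the layering construction (see \cite{CD}). Declare $v$ and $w$
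equivalent if $|v|=|w|=k$ and they are joined by a chain on which
$|\cdot|\ge k$. By Lemma \ref{thin}, the classes have diameter at most
$30$. Join two classes by an edge if they contain adjacent points. A class
of height $k\geq1$ has exactly one neighbor of height $k-1$ and none of
height $k$, so we get a rooted tree $\tree$. Descending from $v$ and $w$
to their common ancestor, we find
\begin{equation}\label{rough}
d_\tree([v],[w])\le\delta(v,w)\le d_\tree([v],[w])+30.
\end{equation}

\begin{lemma}\label{notripod}
The tree $\tree$ contains no tripod with three legs of length $R=1000$.
\end{lemma}

\begin{proof}
Suppose that $o,a_1,a_2,a_3\in U$ represent the center and the ends of
such a tripod. Let $\alpha_i$ shadow a geodesic chain from $o$ to $a_i$,
and put $Y=\alpha_1\cup\alpha_2\cup\alpha_3$. For $p\in\alpha_i$ we have
$\delta(o,p)+\delta(p,a_i)\le R+34$, while $\delta(a_i,a_j)\ge2R$ for
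$i\ne j$. Hence
\begin{equation}\label{legs}
\delta(p,p')\ge\delta(o,p)+\delta(o,p')-68,\qquad
p\in\alpha_i,\quad p'\in\alpha_j,\quad i\ne j.
\end{equation}
This inequality holds for every translate of $Y$ as well. Using a
partition of unity subordinate to the translates of $V$, choose a
continuous $\chi:U\to\RR$ with $|\chi(v)-|v||\le1$. Put $k=100$.

Consider any translate of $Y$. We keep the same names for its parts, and
we call the integer $t=|o|$ its \emph{level}. We make three observations.

First, two different legs cannot meet the same component of
$\{\chi>t+k\}$. For points $p,p'$ in such a component, Lemma \ref{thin}
gives
$$
\delta(p,p')\le|p|+|p'|-2t-2k+28\le\delta(o,p)+\delta(o,p')-2k+28,
$$
which contradicts \eqref{legs}.

Second, at most one leg meets $\{\chi<t-k\}$. Any geodesic of $\tree$ from
$[o]$ to the class of a point of this set begins with the same $k-1$
descending edges. So by \eqref{rough} two such points satisfy
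$\delta(p,p')\le\delta(o,p)+\delta(o,p')-2(k-1)+30$, and \eqref{legs}
applies again.

Third, each leg contains a point where $|\chi-t|=2k$. Otherwise Lemma
\ref{thin} would give $R\le\delta(o,a_i)\le6k+29$. We \emph{mark} one such
point on each leg.

Now identify $U$ with a leaf $W=W^u(x_0)$, and let $A(r)$ be the area of
$B^u(x_0,r)$. There is $R_1\geq r_0$ such that, for every $z\in W$, the
ball $B^u(z,R_1)$ contains a translate of $Y$. To see this, choose
$\gamma$ with $d(\gamma x_0,z)\le\operatorname{diam}M$. The function
$d^u(x,W^u(x)\cap W^s(y))$ is continuous and $\Gamma$-invariant, so it is
bounded on pairs $x,y$ at bounded distance, and $\gamma Y$ will do.
Therefore $B^u(x_0,r)$ contains a family of at least $cA(r-R_1)$ pairwise
disjoint translates of $Y$. Let $n_t$ be the number of those of level $t$.
Let $m_t$ be the number of components of $\{|\chi-t|>k\}$ which contain a
marked point of one of these $n_t$ translates.

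We claim that $n_t\le2m_t$. In each of the $m_t$ components choose an
embedded finite tree containing the marked points of level $t$ which lie
there. For each of the $n_t$ translates, follow its three legs from the
center until they first meet one of the trees. By the first two
observations they reach three different trees. The union of these three
paths contains a triod which meets the trees only at its ends, and the
triods are pairwise disjoint. Contracting each tree to a point gives a
simple planar bipartite graph with $n_t+m_t$ vertices and $3n_t$ edges.
Euler's formula yields $3n_t\le2(n_t+m_t)$, as claimed.

Next we bound $\sum m_t$. Let $p$ be a marked point in one of the $m_t$
components. The unbounded connected set $N(p)$ contains a point $z$ with
$d^u(x_0,z)=r$. On the connected set $N(p)\cup B^u(z,r_0)$ we have
$|\chi-\chi(p)|\le4$, so $B^u(z,r_0)$ lies in the same component as $p$.
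We choose one such ball for each component. For fixed $t$ the balls are
disjoint. Since $\chi(p)=t\pm2k$, a given point lies in one of them for at
most $18$ values of $t$. Their areas are bounded below, and so
$$
cA(r-R_1)\le\sum_tn_t\le2\sum_tm_t\le C\bigl(A(r+R_1)-A(r-R_1)\bigr).
$$
This holds for all large $r$, with constants independent of $r$. Thus $A$
grows exponentially, contrary to (A1).
\end{proof}

\begin{lemma}\label{phi}
After passing to a finite cover and replacing $F$ by $F^2$, there are
$\kappa>1$, a homomorphism $\tau:\Gamma\to\RR$ and a continuous function
$\Phi:U\to\RR$, constant on each $N(u)$, such that
$$
\Phi\circ\gamma=\Phi+\tau(\gamma),\qquad \Phi\circ F=\kappa\Phi,\qquad
\tau\circ\vp=\kappa\tau.
$$
Moreover, $\{\Phi>t\}$ and $\{\Phi<t\}$ are nonempty and path-connected
for every $t$.
\end{lemma}

\begin{proof}
The midpoints of the geodesics of length $2R$ in $\tree$ form a subtree
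$\tree_0$, which has no branch point by Lemma \ref{notripod}. By
($\delta$1), ($\delta$2) and \eqref{rough}, every vertex of $\tree$ is
within a bounded distance of the midpoints of arbitrarily long geodesics.
So $\tree_0$ is a bi-infinite line and $\tree$ lies in a bounded
neighborhood of it. Projecting to $\tree_0$ gives a surjection
$b:U\to\ZZ$ with
$$
\bigl||b(u)-b(v)|-\delta(u,v)\bigr|\le C.
$$
Pass to a finite cover so that $\Gamma$ fixes both ends of this line.
Then $b(\gamma u)=b(u)+\tau(\gamma)+O(1)$, uniformly in $\gamma$ and $u$,
for a nonzero homogeneous quasimorphism $\tau$.

As $F$ is Lipschitz, $|\tau\circ\vp|\le C|\tau|+C$. Fix $\gamma_0$ with
$\tau(\gamma_0)\ne0$. Given $\gamma$ and $n$, choose $m$ so that
$\tau(\gamma^n\gamma_0^{-m})$ is bounded. Then
$\tau(\vp(\gamma^n\gamma_0^{-m}))$ is bounded too. Dividing by $n$ shows
that $\tau\circ\vp=\kappa\tau$, where
$\kappa=\tau(\vp(\gamma_0))/\tau(\gamma_0)$. By ($\delta$1) it follows
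that $b\circ F=\kappa b+O(1)$. If $|\kappa|\le1$ then $b(F^nu)=O(n)$,
which contradicts ($\delta$2). Replacing $F$ by $F^2$ we get $\kappa>1$.

Following Franks \cite{Fr}, put $\Phi=\lim\kappa^{-n}b\circ F^n$. Then
$\Phi-b$ is bounded and $\Phi\circ F=\kappa\Phi$. From
$b(F^n\gamma u)=b(F^nu)+\kappa^n\tau(\gamma)+O(1)$ we get
$\Phi\circ\gamma=\Phi+\tau(\gamma)$, so $\tau$ is a homomorphism. If
$F^nu$ and $F^nv$ are adjacent then $|\Phi(u)-\Phi(v)|\le C\kappa^{-n}$.
Hence $\Phi$ is continuous, and it is constant on each $N(u)$.

Finally, let $\Phi(u),\Phi(v)>t$. On a path shadowing a geodesic chain
from $F^nu$ to $F^nv$ we have
$\Phi\ge\kappa^n\min\{\Phi(u),\Phi(v)\}-C$, which exceeds $\kappa^nt$ for
large $n$. Its image under $F^{-n}$ joins $u$ to $v$ in $\{\Phi>t\}$. The
set $\{\Phi<t\}$ is treated in the same way.
\end{proof}

\begin{lemma}\label{abelian}
The kernel $\Pi$ of $\tau$ is abelian.
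\end{lemma}

\begin{proof}
Suppose $\gamma\in[\Pi,\Pi]$ is nontrivial. As $\Gamma$ acts freely on
$U$, there is an open disc disjoint from its image under $\gamma$. The
function $\Phi$ is not constant on this disc, since otherwise it would be
locally constant on all of $U$ by the density of the orbits. Among
uncountably many parallel arcs in the disc we find one of $\mu$-measure
zero on which $\Phi$ is not constant. The local extreme values of $\Phi$
form a countable set. So we can choose a subarc $\alpha$ from $p_-$ to
$p_+$ such that $\Phi(p_-)<\Phi<\Phi(p_+)$ on its interior, and such that
neither $\Phi(p_-)$ nor $\Phi(p_+)$ is a local extreme value. Fix
$\Phi(p_-)<t_-<t_+<\Phi(p_+)$ and let $\Sigma=\{t_-\le\Phi\le t_+\}$.

For $\eta\in\Pi$, form a loop from $\alpha$, a path from $p_+$ to
$\eta p_+$ in $\{\Phi>t_+\}$, the arc $\eta\alpha$ reversed, and a path
from $\eta p_-$ to $p_-$ in $\{\Phi<t_-\}$. Let $w_\eta(z)$ be its winding
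number about $z\in\Sigma\setminus(\alpha\cup\eta\alpha)$. A loop which
misses $\Sigma$ misses the unbounded connected set $N(z)$, so it has
winding number zero about $z$. Hence $w_\eta$ does not depend on the two
connecting paths. It has compact support, and it is bounded because both
arcs are locally flat by the Schoenflies theorem. Since $\Pi$ preserves
$\Phi$ and the orientation, we have
$w_{\eta\eta'}=w_\eta+w_{\eta'}\circ\eta^{-1}$ almost everywhere on
$\Sigma$. Thus $\eta\mapsto\int_\Sigma w_\eta\,d\mu$ is a homomorphism to
$\RR$, and it vanishes on $\gamma$.

On the other hand, $\alpha$ and $\gamma\alpha$ are disjoint. The points
$p_+$ and $\gamma p_+$ lie in the closure of the path-connected set
$\{\Phi>\Phi(p_+)\}$, which misses both arcs. We can therefore join them
by a path in $\{\Phi>t_+\}$ which meets $\alpha\cup\gamma\alpha$ only in
two short terminal subarcs. The same holds at the lower ends. After
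discarding loops which miss $\Sigma$, we are left with a Jordan curve
containing $\alpha\cap\Sigma$. So $w_\gamma$ is, up to sign, the indicator
function of the part of $\Sigma$ inside this curve. That part has nonempty
interior, hence positive measure. This is a contradiction.
\end{proof}

The results of this section and the previous one give the first criterion.

\begin{theorem}\label{thmgps}
If $\dim E^u=2$, $f$ has global product structure and $L>1$, then $f$ is
algebraic.
\end{theorem}

\begin{proof}
By Proposition \ref{compactfibre} we may assume that every $N(u)$ is
unbounded. After passing to a finite cover, $\Gamma$ is metabelian by
Lemma \ref{abelian}. The cover $\Mt$ is a product of two Euclidean spaces,
so $\Gamma$ is torsion-free, and it is polycyclic by (A4). Thus $\Pi$ and
$G=\tau(\Gamma)$ are free abelian of finite rank.

The group $G$ acts on $\Pi\otimes\mathbb{C}$ by conjugation, and $\vp$,
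which acts on $G$ as multiplication by $\kappa$, permutes the finitely
many weights of this action. So there is $p\ge1$ such that all the weights
are trivial on $(\kappa^p-1)G$. This subgroup has finite index in $G$ and
acts unipotently on $\Pi$, so its preimage in $\Gamma$ is nilpotent and of
finite index. Hence $\Mt$ has polynomial volume growth, and (A2) applies.
\end{proof}

\section{Classification in the absence of asymptotic leaves}\label{claas}

In this section, up to Theorem \ref{thmas}, $f$ is transitive, has no
asymptotic stable leaves, and $\dim E^u=2$. We distinguish two cases.

\no{\bf Case 1: there is a tame Jordan curve.}
Let $\Delta$ be the closed disc which it bounds in its leaf. A Jordan
curve of diameter at most $R$ in an unstable leaf bounds a disc whose
diameter is bounded in terms of $R$, as one sees by contracting it into a
chart with a power of $F^{-1}$. A holonomy sends $\Delta$ to the disc
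bounded by the image of the curve. By (H3), all holonomies are therefore
defined on $\Delta$, and their images have uniformly bounded diameter.

Stable leaves are dense in $M$, so every $x\in\Mt$ is an interior point of
a $\Gamma$-translate of one of these images. By the local product
structure and compactness, there is a fixed $\varepsilon>0$ such that the
translate can be chosen to contain $B^u(x,\varepsilon)$. Proposition
\ref{bounded} shows that $f$ is algebraic.

\no{\bf Case 2: there is no tame Jordan curve.}
We shall show that $f$ satisfies the hypotheses of Theorem \ref{thmgps}.

\begin{lemma}\label{notriod}
There is no tame triod.
\end{lemma}

\begin{proof}
Otherwise, by Lemma \ref{limits}, every point of $\Mt$ is the center of a
tame triod. Let $\alpha$ be a tame arc and $z$ an interior point of
$\alpha$. The union of $\alpha$ with a tame triod centered at $z$ contains
no Jordan curve, so each leg meets $\alpha$ in an initial subarc. Hence
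some leg $\beta_z$ meets $\alpha$ only at $z$. Let $Y_z$ be a tame triod
centered at an interior point of $\beta_z$ and small enough to miss
$\alpha$. If $z\ne z'$ and $Y_z$ met $Y_{z'}$, the tame set
$\alpha\cup\beta_z\cup Y_z\cup Y_{z'}\cup\beta_{z'}$ would contain a
Jordan curve. So the $Y_z$ are uncountably many disjoint triods in a
plane, contrary to (A5).
\end{proof}

It follows that the union of two tame arcs which meet is an arc. By
Proposition \ref{exist} and Lemma \ref{limits}, every point is interior to
a tame arc. So the union $\ell(x)$ of all tame arcs through $x$ is
linearly ordered, without endpoints, and by separability it is exhausted
by a sequence of arcs. We give this \emph{tame line} its order topology.
Limit holonomies of $\ell(x)$ are defined as before, with uniform
convergence on compact subarcs. They are injective monotone maps into tame
lines, and Lemma \ref{limits} holds for them by a diagonal argument.

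\begin{lemma}\label{flow}
After passing to a finite cover, there is a continuous flow $\psi$ on
$\Mt$ whose orbits are the tame lines and which commutes with $\Gamma$ and
with all holonomies. Moreover, $F\psi_tF^{-1}=\psi_{at}$ for some constant
$a$ with $|a|>1$.
\end{lemma}

\begin{proof}
Fix $x_0$ and put $\ell=\ell(x_0)$. Let $E$ be the space of limit
holonomies of $\ell$, and $E_0$ the subset of those fixing $x_0$. We first
show that an increasing $g\in E_0$ is the identity. Suppose $g(z)\ne z$,
say with $z>x_0$. If $g(z)<z$, then $g^n(z)$ converges in $[x_0,z]$. The
limit holonomies $g^n$ then bring $z$ and $g(z)$ arbitrarily close,
contrary to Lemma \ref{limits}(iii). If $g(z)>z$, the points
$z_n=g^{-n}(z)$ decrease to a fixed point $z_\infty\in[x_0,z)$. Then
$g^n(z_n)=z$ and $g^n(z_\infty)=z_\infty$, contrary to the equicontinuity
of the $g^n$ on $[x_0,z]$. So $E_0$ is a group of order at most two.

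The map $E\to\Mt$, $g\mapsto g(x_0)$, is continuous, proper and onto.
Suppose $g(x_0)=g'(x_0)=x$, and let $k$ be a limit holonomy of $\ell(x)$
with $k(x)=x_0$. Then $kg$ and $kg'$ lie in $E_0$, and the injectivity of
$k$ gives $g'\in gE_0$. Thus $E\to\Mt$ is a covering of degree at most
two, which is trivial because $\Mt$ is simply connected. Holonomies
preserve its sheets by continuity, and so does a subgroup of $\Gamma$ of
index at most two. After passing to a finite cover, there is therefore for
each $x$ exactly one limit holonomy $g_x$ of $\ell$ with $g_x(x_0)=x$. It
depends continuously on $x$, and
\begin{equation}\label{commute}
k\circ g_x=g_{k(x)}\qquad\text{for every limit holonomy $k$ of $\ell(x)$}.
\end{equation}
Taking $k(x)=x_0$ in \eqref{commute} shows that $g_x$ maps $\ell$ onto
$\ell(x)$. It also follows that the maps $g_z$, $z\in\ell$, form a group
acting freely and transitively on $\ell$. By (A6) we can identify $\ell$
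with $\RR$, and $x_0$ with $0$, so that $g_s(t)=s+t$. Put
$\psi_t(x)=g_x(t)$. Then
$$
\psi_t(\psi_s(x))=g_{g_x(s)}(t)=g_x(g_s(t))=\psi_{s+t}(x),
$$
and $\psi$ commutes with all limit holonomies by \eqref{commute}.

The map $F$ permutes the tame lines and conjugates limit holonomies to
limit holonomies. If $F\psi_tF^{-1}(x_0)=\psi_{a(t)}(x_0)$, applying $g_x$
gives the same identity at $x$. The function $a(t)$ is additive and
monotone, hence linear. Finally, $F^{-n}$ shrinks the orbit segments of
time one uniformly to points, whereas their diameters are bounded below.
So $|a|>1$.
\end{proof}

\begin{lemma}\label{submersion}
After passing to a finite cover, there is a topological submersion
$\Phi:\Mt\to\RR$ whose level sets are locally products of an orbit segment
of $\psi$ and a stable plaque. It satisfies
$\Phi\circ\gamma=\Phi+\mathrm{const}$ for $\gamma\in\Gamma$, and
$\Phi\circ F=\pm\kappa\Phi+\mathrm{const}$ for some $\kappa>1$.
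\end{lemma}

\begin{proof}
Let $\mu$ be the family of measures on unstable leaves given by (A3). Each
$\psi_t$ transforms it into another invariant family, so it multiplies
$\mu$ by a constant $c(t)$. Conjugating by $F$ gives $c(at)=c(t)$, and
therefore $c(t)=\lim c(a^{-n}t)=1$.

By (A7), each point of an unstable leaf has a flow box
$(-\varepsilon,\varepsilon)\times T$, where $T$ is an arc. In this box
$\mu=dt\times\nu$ for a locally finite measure $\nu$ of full support on
$T$. It has no atoms. Indeed, the stable leaf through an atom is dense in
$M$, and holonomies preserve both $\mu$ and $dt$, so a compact subarc of
$T$ would carry infinitely many atoms of the same mass. Thus $\nu$-length
is a coordinate on $T$. Extend it to a neighborhood in $\Mt$ by making it
constant on orbit segments and stable plaques.

These local functions agree on overlaps up to sign and an additive
constant. As $\Mt$ is simply connected, they can be adjusted to give a
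global function $\Phi$, and a finite cover removes the signs for $\Gamma$.
Since $F$ rescales both $\mu$ and $dt$ by constants, it rescales $\Phi$ by
a constant $\pm\kappa$. By compactness there is $c>0$ such that
\begin{equation}\label{range}
\Phi(B^u(x,1))\supset[\Phi(x)-c,\Phi(x)+c]\qquad\text{for all }x.
\end{equation}
The oscillation of $\Phi$ on $F^{-n}B^u(x,1)$ tends to zero, so
$\kappa>1$.
\end{proof}

We finish Case 2 as one does for codimension one foliations without
holonomy. Cover $M$ by finitely many of the charts above and take a
subordinate partition of unity $\{\beta_i\}$. For $x\in\Mt$ and small $t$,
shift the coordinate $\Phi$ by $\beta_i(x)t$ in the $i$-th chart, for each
$i$ in turn. This gives a continuous map $p(x,t)$, defined for
$|t|\le\varepsilon$ with $\varepsilon$ independent of $x$, such that
$p(x,0)=x$ and $\Phi(p(x,t))=\Phi(x)+t$. Iterating $p$ deforms $\Mt$ onto
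any level set $H$ of $\Phi$. So $H$ is connected and simply connected.

Let $S\subset H$ be a stable leaf. The flow $\psi$ permutes the stable
leaves, and the map
\begin{equation}\label{level}
\RR\times S\to H,\qquad (t,y)\mapsto\psi_t(y),
\end{equation}
is a local homeomorphism. Its images for different leaves $S$ are open and
either equal or disjoint, so it is onto. Its fibres are the orbits of the
free action $(t,y)\mapsto(t-s,\psi_s(y))$ of the group
$\{s:\psi_s(S)=S\}$. Hence \eqref{level} is a covering, and therefore a
homeomorphism.

By \eqref{range} and $\kappa>1$, every unstable leaf $W$ satisfies
$\Phi(W)=\RR$. So $W$ meets $H$, and being $\psi$-invariant it meets $S$.
Suppose it met $S$ in two points. A power of $F^{-1}$ would bring them
into one flow box, where they have the same value of $\Phi$. They would
then differ by some $\psi_t$ with $t\ne0$, contrary to the injectivity of
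\eqref{level}. Thus $f$ has global product structure. Finally,
$|\Phi(x)-\Phi(y)|\le C(d(x,y)+1)$, so $L\ge\kappa>1$. Theorem
\ref{thmgps} applies, and we have proved the second criterion.

\begin{theorem}\label{thmas}
If $\dim E^u=2$, $f$ is transitive and $f$ has no asymptotic stable
leaves, then $f$ is algebraic.
\end{theorem}

We can now collect our results.

\begin{theorem}\label{main}
For an Anosov diffeomorphism $f$ of a closed connected manifold with
$\dim E^u=2$, the following conditions are equivalent:
\begin{itemize}
\item[(a)] $f$ is topologically conjugate to a hyperbolic affine
automorphism of an infranilmanifold;
\item[(b)] $f$ is transitive and has no asymptotic stable leaves;
\item[(c)] $f$ has global product structure and positive fundamental group
entropy.
\end{itemize}
\end{theorem}

\begin{proof}
By Theorems \ref{thmgps} and \ref{thmas}, it remains to derive (b) and (c)
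from (a). By (A2), $f$ has global product structure and $d^u$ is bounded
by a polynomial in $d$. So $L>1$, and $f$ is transitive by Section
\ref{gps}. The existence of asymptotic leaves is invariant under
topological conjugacy. We may therefore take $\Mt$ to be a nilpotent Lie
group $N$ with a left-invariant metric, the leaves being the cosets $xN^s$
and $xN^u$. The product map $N^u\times N^s\to N$ is polynomial with
polynomial inverse. So for $h$ as in the Introduction, $y^{-1}h(y)\in N^u$
is a polynomial function of $y$. If it is bounded it is constant, and then
$d^u(y,h(y))$ is constant.
\end{proof}

\begin{corollary}\label{dehn}
Suppose that $\dim E^u=2$ and that $\pi_1(M)$ has a polynomial Dehn
function, as happens when $M$ has a metric of nonpositive curvature. Then
$f$ is algebraic if and only if it has global product structure.
\end{corollary}

\begin{proof}
We must show that global product structure implies $L>1$. It implies that
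$f$ is transitive and $M$ is aspherical. By (A3), after passing to a
finite cover and an iterate, there are a class $\omega\in H^2(M;\RR)$ with
$f^*\omega=e^{h}\omega$, $h>0$, and a singular $2$-cycle $z$ with
$\langle\omega,z\rangle=1$. Replace the edges of $f^nz$ by homotopic
geodesics, which have length at most $CL_n$, and fill the resulting
triangles with discs of area at most a polynomial in $L_n$. As
$\pi_2(M)=0$, the new cycle is homologous to $f^nz$. So $e^{hn}$ is
bounded by a polynomial in $L_n$.
\end{proof}

\begin{corollary}\label{low}
Suppose that $\dim M\le7$, $\dim E^u=2$, and $f$ satisfies {\rm (b)} or
{\rm (c)}. Then either $M$ is homeomorphic to a flat manifold, or
$\dim M=6$ and $M$ is homeomorphic to an infranilmanifold modeled on
$\hg_3\oplus\hg_3$, where $\hg_3$ is the Heisenberg algebra.
\end{corollary}

\begin{proof}
By \cite{LW}, the only nonabelian real Anosov Lie algebras of dimension at
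most $7$ are $\hg_3\oplus\hg_3$ and the free $2$-step nilpotent algebra
$\fg_3$ on three generators. For $\fg_3$ the eigenvalues on the center
are, up to sign, the inverses of those on the abelianization. So exactly
three eigenvalues expand, and $\fg_3$ is excluded.
\end{proof}

In dimension $5$ every Anosov diffeomorphism either has codimension one
or satisfies $\dim E^u=2$ after a possible time reversal. So Theorem
\ref{main} applies to all the cases left open there by \cite{Fr,Ne}.

\begin{remark}
The second alternative in Corollary \ref{low} does occur (cf.
\cite{De}). Let $K$ be a totally real quartic field with a quadratic
subfield $K_0$, and let $\theta\in K$ be a Pisot unit of degree $4$.
Multiplication by $\theta$ on $K\simeq K_0^2$, and by its relative norm on
$K_0$, is an automorphism of the Heisenberg algebra over $K_0$. Over
$\mathbb{Q}$ it is an Anosov automorphism of a rational form of
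$\hg_3\oplus\hg_3$ with exactly two expanding eigenvalues.
\end{remark}

\section{Appendix: results used}\label{app}

We state here the known facts used above.

\no(A1) The stable and unstable leaves of an Anosov diffeomorphism are
homeomorphic to Euclidean spaces, so the leaves in $\Mt$ project
injectively to $M$. They have polynomial volume growth (see \cite{Ha}).
If $f$ is transitive, all the leaves are dense in $M$ and in each finite
cover of $M$.

\no(A2) The diffeomorphism $f$ is algebraic if and only if it has global
product structure and there is a polynomial $P$ such that
$d^s(x,z)+d^u(y,z)\le P(d(x,y))$ for $z=W^s(x)\cap W^u(y)$ \cite{Ha}. It
is also algebraic if it has global product structure and $\Mt$ has
polynomial volume growth (\cite{BrM}, as stated in \cite{Ha}).

\no(A3) If $f$ is transitive, the unstable leaves carry a family of Radon
measures of full support which is invariant under $\Gamma$ and under
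holonomies. The map $F$ multiplies it by $e^h$, where $h>0$ is the
topological entropy \cite{RS}. Any two invariant families of Radon
measures are proportional \cite{BM}. If $E^s$ and $E^u$ are oriented and
$f$ preserves the orientations, there is a nonzero class
$\omega\in H^{\dim E^u}(M;\RR)$ with $f^*\omega=e^h\omega$ \cite{RS}.

\no(A4) A solvable group which is the fundamental group of a closed
aspherical manifold is polycyclic \cite{Bi}.

\no(A5) A family of pairwise disjoint triods in the plane is countable
\cite{Mo}; a triod is a union of three arcs meeting only at a common
endpoint. If three open sets cover a solid triangle and each contains the
corresponding side, they have a common point (a form of Sperner's lemma).

\no(A6) A group of homeomorphisms acting freely and transitively on the
line is conjugate to the group of all translations (H\"older's theorem;
see \cite{Na}).

\no(A7) A continuous flow without fixed points on a surface has, at each
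point, a local cross-section which is an arc \cite{Wh,Hj}.

\end{document}
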